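\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\lcm}{\mathrm{lcm}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\T}{\mathcal{T}_{d,N}}
\newcommand{\Tg}{\mathcal{T}^{\mathrm{gen}}_{d,N}}

\begin{document}

\title{Torsion orders of Fano hypersurfaces and factorials}
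\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J70, 14C25; Secondary 14E08, 14M20, 19D45}

\keywords{Torsion order, decomposition of the diagonal, Fano hypersurfaces, unirationality, Milnor $K$-theory}

\begin{abstract}
By a theorem of Roitman, the torsion order of a smooth Fano hypersurface of degree $d$ in $\PP^N$ divides $d!$, whereas the known lower bounds grow only exponentially in $d$.
We prove that the growth is factorial.
In any characteristic, the torsion order of a very general Fano hypersurface is at least $d!/(C\log N)^d$, and it is at least $\sqrt{d!}/C^d$ however large $N$ is. Here $C$ is an absolute constant.
The same bounds follow for the degree of any unirational parametrisation.
For the generic hypersurface, the torsion order is at least $d!/4^d$ and agrees with $d!$ at every prime $p>\sqrt d$.
\end{abstract}

\maketitle

\section{Introduction}

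Let $X$ be a smooth projective variety over a field $K$.
Its \emph{torsion order} $\Tor(X)$ is the least positive integer $e$ for which there is a decomposition of the diagonal
\[
e\Delta_X = z\times X + Z \quad\text{in } \CH_{\dim X}(X\times X),
\]
where $z$ is a zero-cycle on $X$ and the cycle $Z$ does not dominate the second factor \cite{BS83, CL17, Kah17}.
It has the following properties (see \cite[\S1]{CL17} and \cite[\S1]{Sch21}).
\begin{enumerate}[label=(T\arabic*),ref=(T\arabic*)]
\item\label{T1} It equals $1$ if $X$ is stably rational, and it divides the degree of every dominant rational map $\PP^{\dim X}\dashrightarrow X$.
\item\label{T2} For any field extension $K'/K$ and any $P,P'\in X(K')$, it annihilates the class of $P-P'$ in $\CH_0(X_{K'})$.
\item\label{T3} $\Tor(X_{K'})$ divides $\Tor(X)$, with equality if $K$ is algebraically closed.
\item\label{T4} If $X\subset\PP^N$ is a hypersurface of degree $d\le N$, then $\Tor(X)$ divides $d!$. This is Roitman's theorem \cite{Roi80}, in the form of \cite[Proposition~5.2]{CL17}.
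\end{enumerate}

Throughout, we fix an algebraically closed field $k$ of arbitrary characteristic and integers $3\le d\le N$.
A hypersurface is \emph{very general} if the ratios of the coefficients of its equation are algebraically independent over the prime field.

\begin{definition}
Let $\T$ be the torsion order of a very general hypersurface of degree $d$ in $\PP^N$ over an algebraically closed field of the same characteristic as $k$.
Let $\Tg$ be the torsion order of the \emph{generic} hypersurface, that is, the generic fibre of the universal family of hypersurfaces of degree $d$ in $\PP^N_k$.
\end{definition}

By \ref{T3} and \ref{T4}, the number $\T$ is well defined and
\[
\T \mid \Tg \mid d!.
\]
The problem of computing torsion orders of Fano hypersurfaces is raised in \cite[\S1]{Sch21}.
The basic lower bounds are the following, from \cite[Introduction]{CL17} and \cite[Theorem~1.1]{Sch21}, respectively.

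\begin{theorem}[Chatzistamatiou--Levine, Schreieder]\label{thm:known}\leavevmode
\begin{enumerate}
\item[(i)] Every positive integer $m\le d$ divides $\Tg$.
\item[(ii)] For $d\ge4$, every positive integer $m\le d-\log_2(N-1)$ that is invertible in $k$ divides $\T$.
\end{enumerate}
\end{theorem}

Part (ii) builds on the degeneration methods of \cite{Kol95, Voi15, CTP16, Tot16, Sch19}.
Lange--Schreieder \cite{LS24} enlarged its range of dimensions, and Lange--Zhang \cite{LZ25} extended it to complete intersections.
Recently, Hotchkiss \cite{Hot26}, B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26} and Liang--Xu \cite{LX26} established between them that $\T>1$ for all $d\ge4$ and all $N$.

For hypersurfaces, every lower bound known to us is a divisor of $\lcm(1,\dots,d)$, whose logarithm is asymptotic to $d$.
The logarithm of Roitman's upper bound is asymptotic to $d\log d$.
This left open whether torsion orders grow exponentially or factorially.

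We decide this question by showing that the integers $m$ in Theorem~\ref{thm:known} can be multiplied together, whether or not they are coprime.
Put
\[
c(N):=\min\left\{n+s \;:\; 2\le s\le n,\ \binom ns\ge N\right\}.
\]
Since $\binom{2s}{s}\ge2^s$, we have $c(N)\le3\lceil\log_2N\rceil$.

\begin{theorem}\label{thm:main}
Let $m_1,\dots,m_r\ge2$ be integers and let $M=m_1\cdots m_r$.
\begin{enumerate}
\item[(i)] If $\sum_i m_i\le d$, then $M$ divides $\Tg$.
\item[(ii)] If $\sum_i (m_i+c(N))\le d$, then $M$ divides $\T$.
\item[(iii)] If $\sum_i (2m_i+2)\le d$ and $N\ge15r^2$, then $M$ divides $\T$.
\end{enumerate}
\end{theorem}

The first consequence is the order of growth. We derive it in Section~\ref{sec:growth}.

\begin{corollary}\label{cor:growth}
There is an absolute constant $C$ such that, for all $3\le d\le N$,
\[
\Tg\ge\frac{d!}{4^d},\qquad
\T\ge\frac{d!}{(C\log N)^d},\qquad
\T\ge\frac{\sqrt{d!}}{C^d}.
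\]
\end{corollary}

Thus $\log\T$ has order of magnitude $d\log d$, uniformly in $N$.
Moreover, Roitman's bound is asymptotically sharp, in the sense that
\[
\log\T\sim\log d!\qquad\text{as } d\to\infty \text{ with } \log N=d^{o(1)}.
\]
For the generic hypersurface, the same holds with no restriction on $N$.

Next, write $\nu_p$ for the $p$-adic valuation.
For a prime $p>\sqrt d$ we have $\nu_p(d!)=\lfloor d/p\rfloor$, so taking all $m_i$ equal to $p$ gives exact values.

\begin{corollary}\label{cor:exact}
Let $p>\sqrt d$ be a prime. Then $\nu_p(\Tg)=\nu_p(d!)$.
If moreover $\lfloor d/(p+c(N))\rfloor=\lfloor d/p\rfloor$, then $\nu_p(\T)=\nu_p(d!)$.
\end{corollary}

Finally, smooth complex hypersurfaces are unirational for $N\ge2^{d!}$ \cite{HMP98, BR21}, a range that Theorem~\ref{thm:known}~(ii) does not reach.
The next statement applies there too. It follows from \ref{T1} and Corollary~\ref{cor:growth}.

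\begin{corollary}
Let $X\subset\PP^N$ be a very general Fano hypersurface of degree $d$.
Every dominant rational map $\PP^{N-1}\dashrightarrow X$ has degree at least $\sqrt{d!}/C^d$.
\end{corollary}

\begin{remark}
Take $d=N=100$ over $\CC$, the example considered in \cite[\S1]{Sch21}.
Theorem~\ref{thm:known}~(ii) gives the divisor $\lcm(1,\dots,93)=2^6\cdot3^4\cdot5^2\cdot7^2\cdot11\cdot13\cdots89$.
Since $c(100)=13$, Theorem~\ref{thm:main}~(ii) gives the divisor
\[
2^{14}\cdot3^8\cdot5^5\cdot7^5\cdot11^4\cdot13^3\cdot17^3\cdot19^3\cdot23^2\cdot29^2\cdot31^2\cdot37^2.
\]
Here we took $(m_i)=(8,8,16,16)$ for the prime $2$ and $(m_i)=(9,9,9,9)$ for the prime $3$.
\end{remark}

\begin{remark}
We do not determine the torsion orders exactly. In particular, the value of $\nu_p(\Tg)$ for $p\le\sqrt d$ remains open.
For very large $N$, we only locate the ratio $\log\T/\log d!$ between $\frac12-o(1)$ and $1$.
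\end{remark}

\subsection{Proof strategy}

The argument has two steps.
\begin{enumerate}
\item[(i)] In Section~\ref{sec:obstruction}, we attach to units $\xi_1,\dots,\xi_q$ on an affine hypersurface $V$ an integer-valued invariant of points, namely the determinant of their valuations.
If $\xi_1\wedge\dots\wedge\xi_q$ is divisible by $M$ at infinity, in a sense made precise there, then this invariant respects rational equivalence modulo $M$ (Proposition~\ref{prop:criterion}).

\item[(ii)] In Sections~\ref{sec:generic} and~\ref{sec:verygeneral}, we construct $V$ from a product $f_1\cdots f_r$, where $f_i$ is a perturbation of a diagonal form $\sum_j\mu_{ij}y_j^{m_i}$.
All $r$ forms involve the \emph{same} variables $y_j$ but have \emph{independent} coefficients.
At a point at infinity, each form therefore contributes its own factor $m_i$ (Lemma~\ref{lem:div}).
\end{enumerate}

Several ingredients come from earlier work.
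Step (i) is a variant of Merkurjev's pairing \cite{Mer08}, as used by Schreieder \cite{Sch19, Sch21} and, on open varieties, by Lange--Schreieder \cite{LS24}.
Replacing Milnor symbols by wedge products of valuations is familiar from tropical $K$-theory \cite{Mik20}.
Degenerations to unions of hypersurfaces of smaller degree appear in \cite{CL17, NO22}.
Our diagonal forms are subforms of the Fermat--Pfister forms of \cite{KM15, Sch21}, up to signs, and the perturbations in Section~\ref{sec:verygeneral} are modelled on Schreieder's polynomials of twisting type.
That a change of basis can keep the degree bounded as the dimension grows was first shown, for quadric bundles, by Hotchkiss \cite{Hot26}; the recursion in Section~\ref{sec:alldim} serves the same purpose.
The new point is the multiplication of the factors $m_i$ in step (ii).

\subsection{Use of generative AI}

The proofs and the text of this paper were produced by an AI system.

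\section{An obstruction using valuations}\label{sec:obstruction}

This section reduces Theorem~\ref{thm:main} to inequalities between valuations.

\subsection{Specialisation}

Hypersurfaces in this subsection may be reducible or non-reduced.
In particular, every non-constant polynomial of degree at most $d$ on $\bA^N$ defines an affine chart of a hypersurface of degree $d$ in $\PP^N$.
The following lemma is a standard form of the specialisation method.

\begin{lemma}\label{lem:spec}
Let $F_0\supset k$ be a field and $Y\subset\PP^N_{F_0}$ a hypersurface of degree $d$.
Let $e$ be either $\Tg$ or $\T$.
There is a finite extension $F/F_0$, with $F=F_0$ in the first case, such that
\[
e(P-P')=0\quad\text{in }\CH_0(Y_L)
\]
for every field extension $L/F$ and all smooth points $P,P'\in Y(L)$.
\end{lemma}

\begin{proof}
Let $G$ be an equation of $Y$.
The field $F_0((\sigma))$ has infinite transcendence degree over $F_0(\sigma)$.
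We can therefore choose a form $H$ of degree $d$ whose coefficients lie in $F_0[[\sigma]]$ and are algebraically independent over $F_0(\sigma)$.
Let $\mathcal X=\{G+\sigma H=0\}\subset\PP^N_{F_0[[\sigma]]}$.
Its generic fibre is a base change of the generic hypersurface, and it is very general.
Hence there is a finite extension $F'/F_0((\sigma))$, trivial in the first case, such that $\Tor(\mathcal X_{F'})$ divides $e$.

The residue field $F$ of $F'$ is finite over $F_0$.
By Cohen's theorem, the valuation ring of $F'$ is isomorphic to $F[[\sigma']]$, compatibly with the maps to $F$.
Given $L/F$, the base change of $\mathcal X$ to $L[[\sigma']]$ is flat and projective with special fibre $Y_L$.
By Hensel's lemma, $P$ and $P'$ lift to sections.
By \ref{T2}, their difference is killed by $e$ in the Chow group of the generic fibre.
Now apply the specialisation homomorphism \cite[\S20.3]{Ful98}.
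\end{proof}

\subsection{Iterated residues}

Suppose that $L=L_q,L_{q-1},\dots,L_0$ are fields such that each $L_j$ with $j\ge1$ has a discrete valuation with residue field $L_{j-1}$.
These valuations compose to a valuation $v_L$ on $L$ with value group isomorphic to $\ZZ^q$.
Their tame symbols compose to a homomorphism $\partial_L\colon K^M_q(L)\to K^M_0(L_0)=\ZZ$ on Milnor $K$-theory, and
\begin{equation}\label{eqn:det}
\partial_L\{a_1,\dots,a_q\}=\pm\det\big(v_L(a_1),\dots,v_L(a_q)\big),
\end{equation}
with a sign independent of the $a_i$.
Indeed, by multilinearity we may assume that each $a_i$ is a unit for $v_L$ or belongs to a fixed list of lifts of the $q$ uniformisers.
Both sides vanish if an entry is a unit or, since $\{a,a\}=\{a,-1\}$, if two entries coincide.
Otherwise both sides are the sign of a permutation, up to a fixed sign.

We call $L$ \emph{$q$-fold complete} if each $L_j$ with $j\ge1$ is complete.
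The example to keep in mind is an iterated Laurent series field $k((\tau_1))\cdots((\tau_q))$.
A finite extension $L'$ of such a field is again $q$-fold complete.
Norms commute with tame symbols of complete fields \cite[\S7.4]{GS06}, so
\begin{equation}\label{eqn:norm}
\partial_L\circ\Nm_{L'/L}=[L'_0:L_0]\,\partial_{L'}.
\end{equation}
We also need Weil's reciprocity law \cite[Proposition~2.2]{Ros96}: for a normal proper curve $\overline C$ over $L$ and any $\beta\in K^M_{q+1}(L(\overline C))$, the sum of $\Nm_{L(Q)/L}\,\partial_Q\beta$ over all closed points $Q\in\overline C$ is zero.

\begin{definition}
Let $L$ be $q$-fold complete and let $V$ be an affine $L$-scheme of finite type.
A \emph{point at infinity} of $V$ consists of an integral closed curve $C\subset V$ and a closed point $Q$ of its normal proper model $\overline C$ that does not lie over $C$.
\end{definition}

Given a point at infinity, we restrict functions on $V$ to $E:=L(C)$.
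Let $v$ be the composite of $\ord_Q$ and $v_{L(Q)}$.
It is a valuation on $E$ extending $v_L$, with value group $\Gamma\cong\ZZ^{q+1}$.
We also write it multiplicatively, so that $|a|<|b|$ means $v(a)>v(b)$, and $|0|=0$.
We call $a\in E$ \emph{bounded} if $\ord_Q(a)\ge0$.
Two facts will be used constantly.
\begin{enumerate}[label=(V\arabic*),ref=(V\arabic*)]
\item\label{V1} If $\ord_Q(a)>\ord_Q(b)$, then $|a|<|b|$. Equivalently, $|a|\le|b|$ implies $\ord_Q(a)\ge\ord_Q(b)$.
\item\label{V2} Some regular function on $V$ is unbounded. All elements of $L$ are bounded.
\end{enumerate}

\begin{proposition}\label{prop:criterion}
Let $Y$, $e$ and $F$ be as in Lemma~\ref{lem:spec}, and let $L\supset F$ be a $q$-fold complete field.
Let $V\subset Y_L$ be an affine open subscheme and let $\xi_1,\dots,\xi_q$ be units on $V$.
For $P\in V(L)$, put
\[
D(P):=\det\big(v_L(\xi_1(P)),\dots,v_L(\xi_q(P))\big)\in\ZZ.
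\]
Let $M$ be a positive integer and assume the following.
\begin{enumerate}[label=(\arabic*),ref=(\arabic*)]
\item\label{c1} At every point at infinity of $V$, we have $v(\xi_1)\wedge\dots\wedge v(\xi_q)\in M\cdot\bigwedge^q\Gamma$.
\item\label{c2} There are smooth points $P,P'\in V(L)$ with $D(P)-D(P')=\pm1$.
\end{enumerate}
Then $M$ divides $e$.
\end{proposition}

\begin{proof}
For a closed point $R\in V$, let
\[
\Phi(R):=\partial_L\,\Nm_{L(R)/L}\{\xi_1(R),\dots,\xi_q(R)\}\in\ZZ,
\]
and extend $\Phi$ linearly to zero-cycles.
By \eqref{eqn:det}, it agrees with $D$ on $V(L)$ up to a fixed sign.

Let $C\subset V$ be an integral closed curve and let $\phi\in L(C)^\times$.
Apply $\partial_L$ to the reciprocity law for $\beta=\{\phi,\xi_1,\dots,\xi_q\}$.
If $Q\in\overline C$ lies over $C$, then
\[
\partial_Q\beta=\ord_Q(\phi)\,\{\xi_1(Q),\dots,\xi_q(Q)\},
\]
so these points together contribute $\Phi(\operatorname{div}\phi)$.
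Any other $Q$ defines a point at infinity.
By \eqref{eqn:norm} and \eqref{eqn:det}, its contribution is an integer multiple of
\[
\partial_{L(Q)}\partial_Q\beta=\pm\det\big(v(\phi),v(\xi_1),\dots,v(\xi_q)\big),
\]
which is divisible by $M$ by \ref{c1}.
Thus $M$ divides $\Phi(\operatorname{div}\phi)$, and $\Phi$ induces a homomorphism $\CH_0(V)\to\ZZ/M$.

By Lemma~\ref{lem:spec} and restriction to $V$, we have $e(P-P')=0$ in $\CH_0(V)$.
Applying $\Phi$ and using \ref{c2} gives $e\equiv0\pmod M$.
\end{proof}

\subsection{A divisibility lemma}

Call a point at infinity \emph{independent} if $v(\xi_1),\dots,v(\xi_q)$ are linearly independent in $\Gamma$.
At any other point at infinity the wedge product is zero, so condition \ref{c1} needs to be checked only at independent ones.

In our applications, the units $\xi_1,\dots,\xi_q$ are divided into lists $\Xi_0,\Xi_1,\dots,\Xi_r$.
At an independent point at infinity, let $\Lambda_i\subset\Gamma$ be the subgroup generated by the valuations of the members of $\Xi_i$.
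The sum of the $\Lambda_i$ is then direct.
An element of $\Lambda_i$ is \emph{primitive} if it belongs to a basis of $\Lambda_i$.

\begin{lemma}\label{lem:div}
Fix an independent point at infinity. Suppose that for $i=1,\dots,r$ we have an identity
\[
f_i=\sum_{j=1}^b\mu_{ij}y_j^{m_i}+S_i
\]
in $E$, with $f_i$ and all $\mu_{ij}$ non-zero. Put $B_i:=\max_j|\mu_{ij}y_j^{m_i}|$ and assume that
\begin{enumerate}[label=(\alph*),ref=(\alph*)]
\item\label{a} $v(f_i)\in\Lambda_0$;
\item\label{b} $v(\mu_{ij})$ and $v(\mu_{ij}/\mu_{il})$ are primitive elements of $\Lambda_i$ for all $j$ and all $l\ne j$;
\item\label{c} $|S_i|<\max(|f_i|,B_i)$.
\end{enumerate}
Then $v(\xi_1)\wedge\dots\wedge v(\xi_q)$ is divisible by $m_1\cdots m_r$ in $\bigwedge^q\Gamma$.
\end{lemma}

\begin{proof}
Fix $i$. By \ref{c} and the ultrametric inequality, at least two of the elements
\[
f_i,\quad\mu_{i1}y_1^{m_i},\quad\dots,\quad\mu_{ib}y_b^{m_i}
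\]
have the maximal absolute value, which is non-zero.
Therefore $m_i\Gamma$ contains an element $\chi_i$ of the form $v(\mu_{ij}/f_i)$ or $v(\mu_{ij}/\mu_{il})$ with $l\neq j$.
By \ref{a} and \ref{b}, we can write $\chi_i=\chi_i'+\chi_i''$ with $\chi_i'$ primitive in $\Lambda_i$ and $\chi_i''\in\Lambda_0$.

Choose a basis of $\Lambda_0$, and for each $i\ge1$ a basis of $\Lambda_i$ containing $\chi_i'$.
Replacing each $\chi_i'$ by $\chi_i$ gives a basis of $\Lambda_0\oplus\dots\oplus\Lambda_r$ that contains $\chi_1,\dots,\chi_r$.
The wedge product of this basis equals $\pm v(\xi_1)\wedge\dots\wedge v(\xi_q)$, and it is divisible by $m_1\cdots m_r$.
\end{proof}

\section{The generic hypersurface}\label{sec:generic}

Here we prove part (i) of Theorem~\ref{thm:main}.
This is the simplest case, because the coefficients $\mu_{ij}$ can be taken from the ground field.

\begin{proposition}\label{prop:generic}
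If $\sum_im_i\le d$, then $M$ divides $\Tg$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:known}~(i), we may assume $r\ge2$.
Let $K$ be the iterated Laurent series field over $k$ in variables $a_{ij}$, for $1\le i\le r$ and $1\le j\le N$.
Let
\[
F_0=L=K((\eta_1))\cdots((\eta_r)),
\]
which is $q$-fold complete for $q=rN+r$. Define
\[
f_i:=\sum_{j=1}^Na_{ij}\big(y_j^{m_i}+y_j\big),\qquad
V:=\big\{f_1\cdots f_r=\eta_1^2\eta_2\cdots\eta_r\big\}\subset\bA^N_L.
\]
The equation has degree at most $d$, so $V$ is an affine chart of a hypersurface $Y$ of degree $d$.
We apply Proposition~\ref{prop:criterion} to the units
\[
\Xi_0=(f_1,\dots,f_r),\qquad \Xi_i=(a_{i1},\dots,a_{iN})\quad(1\le i\le r).
\]

\textit{Condition \ref{c1}.}
At an independent point at infinity, use Lemma~\ref{lem:div} with $\mu_{ij}=a_{ij}$ and $S_i=\sum_ja_{ij}y_j$.
Hypotheses \ref{a} and \ref{b} are clear.
Choose $j$ with $\ord_Q(y_j)$ minimal. This minimum is negative by \ref{V2}, so
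\[
\ord_Q(S_i)\ge\ord_Q(y_j)>m_i\,\ord_Q(y_j)=\ord_Q(a_{ij}y_j^{m_i}).
\]
By \ref{V1} we get $|S_i|<B_i$, which gives \ref{c}.

\textit{Condition \ref{c2}.}
Set $y_j=0$ for $j>r$.
The Jacobian matrix of $f_1,\dots,f_r$ with respect to $y_1,\dots,y_r$ at the origin is $(a_{ij})_{i,j\le r}$, which is invertible over $K$.
By Hensel's lemma in $K[[\eta_1,\dots,\eta_r]]\subset L$, there are points $P,P'\in V(L)$ at which $(f_1,\dots,f_r)$ takes the values
\[
(\eta_1,\ \eta_1\eta_2,\ \eta_3,\dots,\eta_r)\qquad\text{and}\qquad(\eta_1^2,\ \eta_2,\ \eta_3,\dots,\eta_r),
\]
respectively, and at which the differentials $df_i$ are linearly independent.
At both points
\[
d(f_1\cdots f_r)=f_1\cdots f_r\sum_i\frac{df_i}{f_i}\ne0,
\]
so they are smooth.
Up to a common sign, $D(P)=1$ and $D(P')=2$.
\end{proof}

\section{Very general hypersurfaces}\label{sec:verygeneral}

We now prove parts (ii) and (iii) of Theorem~\ref{thm:main}.
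A finite extension of the ground field would destroy the independence of the constants $a_{ij}$ modulo $m_i$.
We therefore replace them by monomials in additional coordinates $x$.
This creates new points at infinity, where a coordinate $x$ tends to zero, and the perturbations $S_i$ have to be negligible there as well.
Sections~\ref{sec:logdim} and~\ref{sec:alldim} achieve this in two different ways.

\subsection{Preliminaries}\label{sec:prelim}

Both hypersurfaces $Y$ will be defined over $F_0=k((t))$.
Since $k$ is algebraically closed, the finite extension provided by Lemma~\ref{lem:spec} for $e=\T$ has the form $F=k((\pi))$.
We take $L=K((\pi))$, where $K$ is an iterated Laurent series field over $k$ in $q-1$ variables.
Then $L\supset F$ is $q$-fold complete, $v_L(t)$ is a positive multiple of $v_L(\pi)$, and $|t|<1$.

Given $n\ge3$, we use coordinates $x_{i\alpha}$ for $1\le i\le r$ and $1\le\alpha\le n-1$, and we put
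\[
x_{in}:=1-x_{i1}-\dots-x_{i,n-1},\qquad
\Pi:=\prod_{i=1}^r\prod_{\alpha=1}^nx_{i\alpha},\qquad
\Xi_i:=\left(\frac{x_{i1}}{x_{in}},\dots,\frac{x_{i,n-1}}{x_{in}}\right).
\]
For each $i$, the coefficients $\mu_{i1},\dots,\mu_{ib}$ will be distinct squarefree monomials in $x_{i1},\dots,x_{in}$, all of the same degree $s\ge2$.

\begin{lemma}\label{lem:monomials}
Let the $x_{i\alpha}$ take non-zero values in a valued field, such that the valuations of the members of $\Xi_1,\dots,\Xi_r$ are linearly independent.
Then $|x_{i\alpha}|\le1$ and $|\Pi|\le|\mu_{ij}|\le1$ for all $i,\alpha,j$, and hypothesis \ref{b} of Lemma~\ref{lem:div} holds.
\end{lemma}

\begin{proof}
Fix $i$. The absolute values $|x_{i1}|,\dots,|x_{in}|$ are pairwise distinct, and the $x_{i\alpha}$ add up to $1$.
Hence the largest absolute value, say $|x_{i\gamma}|$, equals $1$.
This gives the inequalities.
It also shows that the elements $v(x_{i\alpha})=v(x_{i\alpha}/x_{i\gamma})$ with $\alpha\ne\gamma$ form a basis of $\Lambda_i$.
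The exponent vector of $\mu_{ij}$, or of $\mu_{ij}/\mu_{il}$ with $l\neq j$, has entries in $\{0,\pm1\}$, and at least two of them are non-zero.
So some entry other than the $\gamma$-th is $\pm1$, which proves primitivity.
\end{proof}

In both constructions, $r(n-1)$ of the variables of $K$ are denoted by $\theta_{i\alpha}$.
We write $x(\theta)$ for the $K$-point with $x_{in}=(1+\sum_\alpha\theta_{i\alpha})^{-1}$ and $x_{i\alpha}=\theta_{i\alpha}x_{in}$ for $\alpha<n$.
At this point, $\Xi_i=(\theta_{i1},\dots,\theta_{i,n-1})$.

\subsection{A bound that is logarithmic in the dimension}\label{sec:logdim}

\begin{proposition}\label{prop:logdim}
If $\sum_i(m_i+c(N))\le d$, then $M$ divides $\T$.
\end{proposition}

\begin{proof}
Choose $n$ and $s$ with $2\le s\le n$, $n+s=c(N)$ and $\binom ns\ge N$. Then $n\ge3$.
Put $b:=N-1-r(n-1)$.
From $N\ge d\ge r(n+s+2)$ we get $r\le b\le\binom ns$, so we can choose monomials $\mu_{ij}$ as in Section~\ref{sec:prelim}.
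On $\bA^N$, use the coordinates $x_{i\alpha}$, $z$ and $y_1,\dots,y_b$, and define
\[
f_i:=\sum_{j=1}^b\mu_{ij}\big(y_j^{m_i}+z^{m_i-1}y_j\big),\qquad W:=f_1\cdots f_r.
\]
The equation
\begin{equation}\label{eqn:log}
t^{r+1}z=(\Pi-z)W
\end{equation}
has degree at most $rn+\sum_i(m_i+s)\le d$, so it defines a chart of a hypersurface $Y$ of degree $d$.
Let $V$ be the open subset $\Pi W\ne0$ of this chart over $L$.
We take $\Xi_0=(\pi,f_1,\dots,f_r)$, so that $q=rn+1$.
The variables of $K$ are the $\theta_{i\alpha}$ together with $\omega_1,\dots,\omega_r$.

\textit{Condition \ref{c1}.}
Fix an independent point at infinity.
Hypothesis \ref{a} of Lemma~\ref{lem:div} is clear, and \ref{b} holds by Lemma~\ref{lem:monomials}.
It remains to prove \ref{c} for $S_i=\sum_j\mu_{ij}z^{m_i-1}y_j$.

Rewrite \eqref{eqn:log} as $z(t^{r+1}+W)=\Pi W$.
By independence we have $|W|\ne|t^{r+1}|$, so $|t^{r+1}+W|$ is the larger of the two. Hence
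\begin{equation}\label{eqn:z}
|z|\le|\Pi|\le1\qquad\text{and}\qquad|z|\le|\Pi W/t^{r+1}|.
\end{equation}
If $|y_j|>|z|$, then the $j$-th term of $S_i$ has absolute value less than $|\mu_{ij}y_j^{m_i}|\le B_i$.
Otherwise, its absolute value is at most $|z|^{m_i}\le|z|^2$.
It therefore suffices to show that
\[
|z|^2<\max(|f_i|,B_i).
\]
If some $y_l$ is unbounded, then $|y_l|>1$, and
\[
|z|^2\le|\Pi|\le|\mu_{il}|<|\mu_{il}y_l^{m_i}|\le B_i.
\]
If all $y_l$ are bounded, then all coordinates are bounded, and hence so are $f_1,\dots,f_r$.
By \ref{V2}, the function $1/(\Pi W)$ is unbounded. Now \eqref{eqn:z} and \ref{V1} give
\[
\ord_Q(z^2)\ge2\,\ord_Q(\Pi W)>\ord_Q(\Pi W)\ge\ord_Q(f_i),
\]
so $|z|^2<|f_i|$.

\textit{Condition \ref{c2}.}
Let $w_1,\dots,w_r\in K^\times$, and set
\[
x=x(\theta),\qquad z=\frac{\Pi\,w_1\cdots w_r}{t+w_1\cdots w_r}\in K[[\pi]]^\times,\qquad y_j=0\ \text{ for } j>r.
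\]
The Jacobian matrix of $f_1,\dots,f_r$ with respect to $y_1,\dots,y_r$ at $y=0$ is $(z^{m_i-1}\mu_{ij})_{i,j\le r}$.
By Lemma~\ref{lem:monomials}, the $r!$ terms of $\det(\mu_{ij})_{i,j\le r}\in K$ have distinct valuations.
So this matrix is invertible over $K[[\pi]]$, and Hensel's lemma provides $y_1,\dots,y_r\in\pi K[[\pi]]$ with $f_i=tw_i$ for all $i$.

The resulting point satisfies \eqref{eqn:log} and lies in $V$.
The differentials of the $f_i$ with respect to $y$ are linearly independent there, so that of $W$ is non-zero.
Since $\Pi-z\ne0$ by \eqref{eqn:log}, the point is smooth.
Let $P$ be the point obtained from $w=(\omega_1,\omega_2,\dots,\omega_r)$, and $P'$ the one obtained from $w=(1,\omega_2,\dots,\omega_r)$.
Then $D(P)=\pm1$ and $D(P')=0$.
\end{proof}

\subsection{A bound that is independent of the dimension}\label{sec:alldim}

The degree of \eqref{eqn:log} grows with $N$ because of the product $\Pi$.
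We now build up this product one factor at a time, by a recursion of degree two whose error terms are the variables $y_j$.

\begin{proposition}\label{prop:alldim}
If $\sum_i(2m_i+2)\le d$ and $N\ge15r^2$, then $M$ divides $\T$.
\end{proposition}

\begin{proof}
Put $s:=2$, $n:=\lfloor N/(3r)\rfloor+1$ and $b:=N-r(n-1)$. Since $n-1\ge5r$, we have
\[
2r(n-1)\le b<2r(n-1)+3r\le\binom n2.
\]
Define a sequence $\lambda_1,\dots,\lambda_b$ as follows.
Its first $rn$ terms are all the $x_{i\alpha}$, in any order.
Then, for $i=1,\dots,r$ in turn, comes the run $x_{i3},x_{i4},\dots,x_{in}$.
This accounts for $2r(n-1)$ terms, and the remaining ones are equal to $1$.
Let $J_i$ be the set of indices of the $i$-th run and let $j_i:=\max J_i$.

Choose the monomials $\mu_{ij}$ so that
\[
\mu_{ij_i}=x_{i1}x_{i2},\qquad\mu_{ij}=x_{i1}\lambda_{j+1}\quad\text{for } j\in J_i\setminus\{j_i\}.
\]
These are distinct. Since $b\le\binom n2$, the other $\mu_{ij}$ can be chosen as required in Section~\ref{sec:prelim}.
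Then
\begin{equation}\label{eqn:divides}
\mu_{il}\ \text{ divides the monomial }\ x_{i1}x_{i2}\,\lambda_{l+1}\cdots\lambda_{j_i}\qquad\text{for all } l\le j_i.
\end{equation}
For $l\in J_i$ this holds by construction, and for $l<\min J_i$ the monomial contains all of $x_{i1},\dots,x_{in}$.

On $\bA^N$, use the coordinates $x_{i\alpha}$ and $u_1,\dots,u_b$.
Put $u_0:=1$ and $y_j:=u_j-\lambda_ju_{j-1}$, so that
\begin{equation}\label{eqn:u}
u_j=\lambda_1\cdots\lambda_j+\sum_{l=1}^j\lambda_{l+1}\cdots\lambda_j\,y_l.
\end{equation}
Define
\[
S_i:=t\,x_{i1}x_{i2}\,u_{j_i}^{m_i-1}y_{j_i},\qquad f_i:=\sum_{j=1}^b\mu_{ij}y_j^{m_i}+S_i.
\]
As a polynomial in $x$ and $u$, each $f_i$ has degree at most $2m_i+2$.
Hence the equation
\begin{equation}\label{eqn:all}
f_1\cdots f_r=t^{3r}
\end{equation}
defines a chart of a hypersurface $Y$ of degree $d$.
Let $V$ be the open subset $\Pi\ne0$ of this chart over $L$.
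We take $\Xi_0=(\pi,f_1,\dots,f_{r-1})$, so that $q=rn$.
The variables of $K$ are the $\theta_{i\alpha}$ together with $\omega_1,\dots,\omega_{r-1}$.

\textit{Condition \ref{c1}.}
Fix an independent point at infinity.
Hypothesis \ref{a} of Lemma~\ref{lem:div} follows from \eqref{eqn:all}, and \ref{b} from Lemma~\ref{lem:monomials}.
To prove \ref{c}, fix $i$ and write $m=m_i$.
All $|\lambda_j|$ are at most $1$, so \eqref{eqn:divides} gives
\[
|x_{i1}x_{i2}|\,|\lambda_{l+1}\cdots\lambda_{j_i}\,y_l|^m\le|\mu_{il}y_l^m|\le B_i\qquad\text{for all } l\le j_i.
\]
Moreover, $|\lambda_1\cdots\lambda_{j_i}|\le|\Pi|\le1$. By \eqref{eqn:u}, we obtain
\[
|x_{i1}x_{i2}|\,|u_{j_i}|^m\le\max(B_i,|\Pi|)\qquad\text{and}\qquad|x_{i1}x_{i2}|\,|y_{j_i}|^m\le B_i.
\]
Since $|t|<1$, it follows that
\[
|S_i|<\max(B_i,|\Pi|).
\]

Suppose that \ref{c} fails. Then $|S_i|\ge\max(|f_i|,B_i)$, and the last inequality forces
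\[
B_i<|\Pi|\qquad\text{and}\qquad|f_i|<|\Pi|.
\]
As $|\Pi|\le|\mu_{il}|$, the first of these gives $|y_l|\le1$ for all $l$.
By \eqref{eqn:u}, all coordinates are then bounded, and hence so are $f_1,\dots,f_r$.
Their product is a non-zero constant, so $\ord_Q(f_i)=0$.
The second inequality and \ref{V1} now give $\ord_Q(\Pi)\le0$, so $1/\Pi$ is bounded too.
Thus every regular function on $V$ is bounded, contradicting \ref{V2}.

\textit{Condition \ref{c2}.}
Fix values of the $x_{i\alpha}$ in $K$ with $\Pi\ne0$.
By \eqref{eqn:u}, we may use $y_1,\dots,y_b$ in place of $u_1,\dots,u_b$ as coordinates.
Substitute $y_{j_i}=t^2y_i'$ for $1\le i\le r$, and set the other $y_j$ equal to zero.
Then $t^{-3}f_i$ is a polynomial in $y_1',\dots,y_r'$ with coefficients in $K[t]$, and
\[
t^{-3}f_i\equiv x_{i1}x_{i2}\,(\lambda_1\cdots\lambda_{j_i})^{m_i-1}\,y_i'\pmod t.
\]
The coefficient of $y_i'$ is non-zero.
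By Hensel's lemma in $K[[\pi]]$, we can therefore solve
\[
f_i=t^3\omega_i\quad(i<r),\qquad f_r=t^3(\omega_1\cdots\omega_{r-1})^{-1},
\]
and the $df_i$ are linearly independent at the solution.
This gives a smooth point of $V(L)$.
Let $P$ be the point obtained from $x=x(\theta)$.
Let $P'$ be the one obtained after replacing $\theta_{11}$ by $1$, which is allowed because $n\ge3$.
Then $D(P)=\pm1$ and $D(P')=0$.
\end{proof}

Propositions~\ref{prop:generic}, \ref{prop:logdim} and~\ref{prop:alldim} together prove Theorem~\ref{thm:main}.

\section{Proof of the growth corollary}\label{sec:growth}

It remains to deduce Corollary~\ref{cor:growth}.
Below, $p$ runs over primes and all implied constants are absolute.
We use the estimates of Chebyshev and Mertens,
\[
\sum_{p\le x}\log p=O(x),\qquad\sum_{p\le x}\frac{\log p}{p}=\log x+O(1).
\]
By partial summation, the first of them also gives $\sum_{p>x}p^{-2}\log p=O(1/x)$.

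\begin{proof}[Proof of Corollary~\ref{cor:growth}]
For each prime $p$, we apply Theorem~\ref{thm:main} with all $m_i$ equal to $p$.

Part (i) gives $\nu_p(\Tg)\ge\lfloor d/p\rfloor$. By Legendre's formula,
\[
\log d!-\log\Tg\le\sum_p\log p\sum_{a\ge2}\frac d{p^a}\le d\sum_{l\ge2}\frac{\log l}{l(l-1)}\le d\log4.
\]
For the last step, note that the terms with $2^{j-1}<l\le2^j$ add up to at most $j2^{-j}\log2$.
This is the first inequality.

Write $c=c(N)$. Part (ii) gives $\nu_p(\T)\ge\lfloor d/(p+c)\rfloor$. If $c<d$, then
\[
\log\T\ge d\sum_{c<p\le d}\left(\frac1p-\frac c{p^2}\right)\log p-\sum_{p\le d}\log p=d\log\frac dc-O(d).
\]
The resulting bound on $\log\T$ is trivial if $c\ge d$.
Since $d!\le d^d$ and $c=O(\log N)$, the second inequality follows.

For the third, suppose first that $N\ge d^2$.
The integer $r=\lfloor d/(2p+2)\rfloor$ is at most $d/6$, so $15r^2\le N$.
Part (iii) therefore gives
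\[
\log\T\ge\sum_{p\le d}\left(\frac d{2p+2}-1\right)\log p=\frac12\,d\log d-O(d).
\]
If instead $N<d^2$, then $c=O(\log d)=O(\sqrt d)$, and the same estimate follows from the previous paragraph.
\end{proof}

\begin{thebibliography}{BBPZ26}

\bibitem[BBPZ26]{BBPZ26} C.~B\"ohning, H.-C. Graf von Bothmer, A.~Pirutka, and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[BR21]{BR21} R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. \textbf{170} (2021).

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).

\bibitem[CL17]{CL17} A.~Chatzistamatiou and M.~Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017).

\bibitem[CTP16]{CTP16} J.-L. Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

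\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem[GS06]{GS06} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[HMP98]{HMP98} J.~Harris, B.~Mazur, and R.~Pandharipande, \emph{Hypersurfaces of low degree}, Duke Math. J. \textbf{95} (1998).

\bibitem[Hot26]{Hot26} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[Kah17]{Kah17} B.~Kahn, \emph{Torsion order of smooth projective surfaces}, Comment. Math. Helv. \textbf{92} (2017).

\bibitem[KM15]{KM15} D.~Krashen and E.~Matzri, \emph{Diophantine and cohomological dimensions}, Proc. Amer. Math. Soc. \textbf{143} (2015).

\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[LS24]{LS24} J.~Lange and S.~Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, arXiv:2409.12834.

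\bibitem[LX26]{LX26} J.~Liang and S.~Xu, \emph{Decompositions of the diagonal of complete intersections in products of projective spaces}, arXiv:2611.18966.

\bibitem[LZ25]{LZ25} J.~Lange and G.~Zhang, \emph{Torsion order and irrationality of complete intersections}, arXiv:2510.24258.

\bibitem[Mer08]{Mer08} A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. Lond. Math. Soc. \textbf{78} (2008).

\bibitem[Mik20]{Mik20} R.~Mikami, \emph{Tropical analogs of Milnor $K$-groups and tropicalizations of Zariski--Riemann spaces}, arXiv:2009.04677.

\bibitem[NO22]{NO22} J.~Nicaise and J.~C. Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math. J. \textbf{171} (2022).

\bibitem[Roi80]{Roi80} A.~A. Roitman, \emph{Rational equivalence of zero-dimensional cycles}, Mat. Zametki \textbf{28} (1980).

\bibitem[Ros96]{Ros96} M.~Rost, \emph{Chow groups with coefficients}, Doc. Math. \textbf{1} (1996).

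\bibitem[Sch19]{Sch19} S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[Sch21]{Sch21} S.~Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021).

\bibitem[Tot16]{Tot16} B.~Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[Voi15]{Voi15} C.~Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. \textbf{201} (2015).

\end{thebibliography}

\end{document}
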